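\documentclass[a4paper,11pt]{article}
\usepackage{enumerate,amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}

\newcommand{\cc}{\mathcal{C}}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\adj}{\mathsf{A}}
\newcommand{\lcac}{\textbf{LCA-closure}}
\newcommand{\cdel}{\textsc{$\cc$-Deletion}}
\newcommand{\claim}[1]{\medskip\noindent{\em Claim #1.}}
\newcommand{\cproof}[1]{\smallskip\noindent{\em Proof of Claim #1.}}
\newcommand{\cqed}{\hfill$\diamond$\medskip}

\title{\bf Deletion to Every CMSO-Definable Class of Bounded Rank-Width has a Polynomial Kernel\\ (hereditary or not)}
\author{Claude}
\date{Autonomous unpublished manuscript}

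\begin{document}
\maketitle

\begin{abstract}
For a graph class $\cc$, the \cdel{} problem asks whether a given graph can be turned into a member of $\cc$ by removing at most $k$ vertices. We prove that \cdel{} has a polynomial kernel whenever $\cc$ has bounded rank-width and is definable in counting monadic second-order logic (CMSO). The input graph is arbitrary, the degree of the polynomial depends only on the bound on the rank-width, and $\cc$ need not be closed under vertex deletion. The theorem therefore covers both {\sc Planar $\mathcal F$-Deletion} and problems, such as {\sc Tree Deletion Set}, that have no $\text{OPT}^{\Oh(1)}$ approximation unless ${\sf P}={\sf NP}$. The main step shows that, after a suitable decomposition, the role that a part of the graph plays in an unknown solution is a linear function of a short vector computed in advance.
\end{abstract}

\section{Introduction}

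Let $\cc$ be a class of graphs. An instance of \cdel{} consists of a graph $G$ and an integer $k$, and the question is whether some set $S$ of at most $k$ vertices satisfies $G\setminus S\in\cc$. Taking for $\cc$ the edgeless graphs, the forests or the trees gives {\sc Vertex Cover}, {\sc Feedback Vertex Set} and {\sc Tree Deletion Set}. The first two classes are {\em hereditary}, that is, closed under vertex deletion, and the third is not.

This difference has strong consequences. When $\cc$ is hereditary, every superset of a solution is a solution, and the task is to hit a family of obstructions. Otherwise a single extra deletion can ruin a solution. Thus {\sc Feedback Vertex Set} has a $2$-approximation~\cite{BBF}, whereas {\sc Tree Deletion Set} has no approximation with ratio polynomial in the optimum unless ${\sf P}={\sf NP}$~\cite{Yan,GLSS}.

We study these problems from the viewpoint of preprocessing. A {\em kernel} of size $f(k)$ is a polynomial time algorithm that maps $(G,k)$ to an equivalent instance whose size and parameter are at most $f(k)$. The meta-theorems of Bodlaender et al.~\cite{Meta} give polynomial kernels for many CMSO-definable problems, but they restrict the {\em input} to graphs of bounded genus. For arbitrary inputs, Fomin, Lokshtanov, Misra and Saurabh~\cite{FLMS} gave a polynomial kernel for every minor-closed class $\cc$ of bounded treewidth. This is the {\sc Planar $\mathcal F$-Deletion} problem. Among dense classes, Kim and Kwon~\cite{KK} handled the graphs of rank-width at most one, and Eiben, Ganian and Kwon~\cite{EGK} asked about larger rank-width. Recently Tsur~\cite{Tsur} showed how to transfer kernels from certain hereditary classes to subclasses defined by finitely many further obstructions.

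All these target classes are hereditary. For the class of trees a polynomial kernel was conjectured not to exist, until Giannopoulou, Lokshtanov, Saurabh and Such\'y~\cite{GLSS} found one. They reduce the problem to a system of linear equations, using the fact that a vertex of a certain kind must keep {\em exactly one} neighbor. Their result raises the question whether trees are a fortunate special case, or whether heredity can be dropped from the general theory.

In this paper we show that it can be dropped. {\em If $\cc$ is CMSO-definable and its members have rank-width at most $r$, then \cdel{} has a kernel of size $\Oh(k^{g(r)})$}, for a function $g$ that does not depend on $\cc$ (Theorem~\ref{thm:main}). The kernel is deterministic and allows vertex weights. It applies, for example, to 2-connected outerplanar graphs, Halin graphs, connected cographs, Hamiltonian graphs of treewidth at most $\eta$, and Eulerian graphs of rank-width at most $r$. It also applies to the class of all graphs of rank-width at most $r$, which is CMSO-definable~\cite{CO}, and so gives the kernel asked for in~\cite{EGK}. As a corollary we handle edge deletion to CMSO-definable classes of bounded treewidth.

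The function $g$ is large, and we do not improve the size of any kernel designed for a single problem. However, $g$ cannot be a constant unless ${\sf NP}\subseteq{\sf coNP/poly}$~\cite{GJLS}. The bound on the width cannot be omitted either. Without it, even adding connectivity to a hereditary property can destroy a polynomial kernel (Proposition~\ref{prop:split}).

\medskip\noindent{\bf Our methods.}
We first compute a set $X$ of polynomially many vertices and a partition of $V(G)\setminus X$ into polynomially many {\em pieces}, with a bounded number of labels on each piece. A {\em flip} of a piece complements the adjacency between some pairs of labels. We prove that, for every solution $S$, every piece has a flip such that
\begin{enumerate}\setlength\itemsep{-.5mm}
\item the vertices of each connected component of the flip have only a bounded number of different neighborhoods in $X\setminus S$, and
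\item the piece has few different neighborhoods in every small subset of $X\setminus S$.
\end{enumerate}
This is an analogue for rank-width of the near-protrusion decomposition of~\cite{FLMS}. Flips have been used to take apart graphs of bounded clique-width in other settings~\cite{BGP,DMT}. To get started we need a rank decomposition of width polynomial in $k$. We find it through directed cuts, using a description of low-rank cuts by digraphs in the spirit of~\cite{LowRank}.

The components of the flips, which we call {\em cells}, may be very numerous. The logical behavior of a cell depends on the unknown set $X\setminus S$, for which there are exponentially many choices. By the two properties above, the possible behaviors form a family of bounded VC-dimension. Functions on such a family are polynomials of bounded degree~\cite{Smo}. Hence we can attach to each cell one vector of polynomial length, such that for {\em every} solution the indicator of each behavior is a linear function of this vector.

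We then keep several successive bases of these vectors, which is the idea of the rule in~\cite{GLSS}. See also~\cite{JP} for sparsification through low-degree polynomials. Since CMSO can count, we work modulo an integer and add a correction term. The outcome is a small instance of a problem in {\sf NP}. To return to \cdel{}, as in~\cite{BTY}, we need {\sf NP}-hardness. The theorem of Lewis and Yannakakis~\cite{LY} requires heredity, so we prove hardness for all infinite classes in our family. The reduction combines a gap problem with a Ramsey graph, in the spirit of~\cite{LundY}.

\section{Basic Notions}

Graphs are finite and simple, and may be empty. We write $[n]=\{1,\dots,n\}$. The {\em trace} of a vertex $v$ on a set $Z$ is $N_G(v)\cap Z$, and the traces of a vertex set are the distinct traces of its vertices. A set $Z$ {\em separates} a family of sets if their intersections with $Z$ are pairwise different. Any $j\geq1$ distinct sets are separated by at most $j-1$ of their elements, since we can keep adding an element that increases the number of different intersections.

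Let $\adj$ be the adjacency matrix of $G$ over $\mathrm{GF}(2)$. The {\em cut-rank} $\rho_G(U)$ is the rank of $\adj[U,V(G)\setminus U]$. This function is symmetric and submodular, so $\rho_G(U\cup U')$ and $\rho_G(U\setminus U')$ are at most $\rho_G(U)+\rho_G(U')$. A set $U$ has at most $2^{\rho_G(U)}$ traces on its complement.

A {\em rank decomposition} of $G$ is a rooted tree $T$ with leaf set $V(G)$ in which every inner node has two children. Let $V_x$ be the set of leaves below a node $x$. The {\em width} of $T$ is $\max_x\rho_G(V_x)$, and the {\em rank-width} of $G$ is the least possible width~\cite{OS}. Deleting a vertex does not increase the rank-width, and decreases it by at most one. If $G$ has $n\geq2$ vertices, then $T$ has a node $x$ with $n/3\leq|V_x|\leq2n/3$. A class has bounded rank-width exactly when it has bounded clique-width~\cite{OS}, and treewidth at most $\eta$ implies rank-width at most $\eta+1$~\cite{OumTw}.

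A {\em region} of $T$ is a connected set $D$ of nodes with at most two neighbors in $T$. We write $V_D$ for the set of leaves of $T$ in $D$. If $T$ has width at most $r$, then $\rho_G(V_D)\leq2r$. For a set $M$ of nodes, $\lcac(M)$ is the smallest superset of $M$ closed under least common ancestors. It contains no leaves other than those of $M$.

\begin{lemma}[\cite{FLMS}]\label{lem:lca}
We have $|\lcac(M)|\leq2|M|$, and every connected component of $T\setminus\lcac(M)$ is a region.
\end{lemma}

Since $T$ is binary, there are at most $4|M|+1$ such components.

A {\em $\Lambda$-colored graph} is a graph with a map from its vertices to a finite set $\Lambda$. For a symmetric relation $R$ on $\Lambda$, the {\em flip} $H\oplus R$ is obtained from $H$ by complementing the adjacency of every two distinct vertices whose colors are related by $R$. We write $jH$ for the disjoint union of $j$ copies of $H$.

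Formulas of CMSO quantify over vertices and vertex sets. They may test equality, adjacency, membership, colors, and conditions $|Y|\equiv a \pmod p$. A class is {\em CMSO-definable} if it consists of the graphs satisfying one sentence. For fixed $q,p\geq1$, we write $H\equiv H'$ if the $\Lambda$-colored graphs $H$ and $H'$ satisfy the same sentences of quantifier depth at most $q$ whose moduli divide $p$. The equivalence classes are called {\em types}. For each $\Lambda$ there are finitely many types, and each is CMSO-definable. Graphs of the same type use the same colors.

\section{A polynomial kernel for \cdel}

Fix an integer $r\geq1$ and a class $\cc$ of graphs of rank-width at most $r$, defined by a CMSO sentence $\varphi$. Types refer to fixed $q$ and $p$ that accommodate $\varphi$. Constants hidden in $\Oh(\cdot)$ may depend on $r$ and $\varphi$. We treat the following weighted problem.

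\begin{center}
\fbox{\begin{minipage}{.95\textwidth}
{\sc Weighted $\cc$-Deletion}\\[1mm]
\begin{tabular}{rl}
{\it Instance:} & A graph $G$, weights $w:V(G)\to\{1,2,\dots\}$, and an integer $k\geq0$.\\
{\it Parameter:} & $k$.\\
{\it Question:} & Is there a set $S\subseteq V(G)$ with $w(S)\leq k$ and $G\setminus S\in\cc$?
\end{tabular}
\end{minipage}}
\end{center}

We may assume that all weights are at most $k+1$. A {\em modulator} is a set $S$ of at most $k$ vertices such that $G\setminus S$ has rank-width at most $r$. Every solution is a modulator.

\subsection{Known Results}

\begin{theorem}[\cite{HO,OumApx}]\label{thm:rw}
Let $G$ have $n$ vertices.
\begin{enumerate}[(a)]
\item For fixed $r$, in time $\Oh(n^3)$ one can find a rank decomposition of width at most $r$ or conclude that none exists.
\item Given $j$, in time $\Oh(8^jn^4)$ one can find a rank decomposition of width at most $3j+1$ or conclude that the rank-width exceeds $j$.
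\end{enumerate}
\end{theorem}

\begin{theorem}[\cite{Cou,Mak,CE}]\label{thm:comp}
For every finite color set, the relation $\equiv$ is preserved by disjoint unions, by flips, and by recoloring along a map between color sets.
\end{theorem}

We use this theorem in two ways. First, suppose that a set $U\subseteq V(G)$ is colored so that vertices of equal color have equal traces on $V(G)\setminus U$. Replace $G[U]$ by a colored graph of the same type, giving each new vertex the outside neighbors of its color. This {\em substitution} does not change the truth of $\varphi$. Indeed, if every outside vertex gets a private color, then $G$ is a flip of the disjoint union of $G[U]$ and $G\setminus U$.

Second, the types over a fixed $\Lambda$ form a finite monoid under disjoint union. So there is an integer $m\geq2$ with $mH\equiv2mH$ for all $\Lambda$-colored graphs $H$.

\begin{theorem}[\cite{CMR,CE,OS}]\label{thm:cmr}
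Fix $r$, $\Lambda$ and a CMSO sentence $\psi$. Given a $\Lambda$-colored graph $H$ of rank-width at most $r$ with positive integer weights, one can compute the least weight of a set $S$ with $H\setminus S\models\psi$, or conclude that there is none, in polynomial time. The degree of the polynomial is an absolute constant.
\end{theorem}

In particular, Theorems~\ref{thm:rw} and~\ref{thm:cmr} let us test membership in $\cc$. This settles the case $k=0$, and we assume $k\geq1$ from now on.

A {\em network} is a digraph with positive integer capacities. A {\em cut} is an ordered partition $(Y_1,Y_2)$ of its nodes into nonempty sets, and its capacity is the total capacity of the arcs from $Y_1$ to $Y_2$.

\begin{theorem}[\cite{LR}]\label{thm:lr}
In a network with $N$ nodes, one can find in polynomial time a cut that minimizes capacity divided by $|Y_1||Y_2|$, up to a factor $\Oh(\log N)$.
\end{theorem}

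\begin{theorem}[\cite{ALMSS,Raz}]\label{thm:lc}
There is $\gamma>0$ such that for infinitely many $\sigma$ a polynomial time algorithm does the following. Given a 3-CNF formula, it outputs a bipartite graph with nonempty edge set $E$ and a nonempty relation $\Pi_e\subseteq[\sigma]\times[\sigma]$ for each $e\in E$. If the formula is satisfiable, some assignment of values in $[\sigma]$ to the vertices satisfies all these relations. Otherwise every assignment satisfies at most $\sigma^{-\gamma}|E|$ of them.
\end{theorem}

\subsection{A structural decomposition}

We begin with a coarse partition of the graph.

\begin{lemma}\label{lem:parts}
There is a polynomial time algorithm that either correctly reports that $G$ has no modulator, or partitions $V(G)$ into at most $2k+1$ {\em parts}, each of which has cut-rank $\Oh(k^4)$ and induces a graph of rank-width at most $r$.
\end{lemma}

\begin{proof}
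Let $n=|V(G)|\geq2$. We assume that $G$ has a modulator $S$, and report that it has none if any step fails. The first claim is a standard consequence of Theorem~\ref{thm:lr}.

\claim{1} If a network with $N$ nodes has a cut of capacity at most $k$ with both sides of size at least $N/4$, then we can find a cut of capacity $\Oh(k\log N)$ with both sides of size at least $N/16$.

\cproof{1} While more than $7N/8$ nodes remain, apply Theorem~\ref{thm:lr} to the remaining network and remove the smaller side of the cut found. The promised cut has ratio at most $64k/N^2$ in the remaining network. So the cut found has capacity $\Oh(k\log N)/N$ times the number of nodes it removes, and all these cuts together have capacity $\Oh(k\log N)$.

At the end at least $N/8$ nodes are removed and at least $7N/16$ remain. Let $F_1$ and $F_2$ be the unions of the removed first sides and second sides. Every arc leaving $F_1$, and every arc entering $F_2$, is counted in one of the cuts found. One of $F_1,F_2$ has at least $N/16$ nodes, and together with its complement it gives the required cut. \cqed

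\claim{2} In any induced subgraph $G'$ of $G$ with $n'\geq2$ vertices, we can find a bipartition of cut-rank $\Oh(k\log n)$ in $G'$ with both sides of size at least $n'/32$.

\cproof{2} Let $s=\Oh(k\log n)$ be an integer, at least $k$, that bounds the capacity in Claim~1 for all $N\leq2n$. If $n'\leq32s$, any split into two nearly equal halves will do. Otherwise $G'\setminus S$ has a bipartition $(A,B)$ with $|A|,|B|\geq(n'-k)/3\geq n'/4$ such that $\adj[A,B]$ has rank at most $r$.

Let $\adj[I,J]$ be a largest invertible submatrix of $\adj[A,B]$. We try all polynomially many choices of $I$ and $J$. The matrix
$$\adj'=\adj[V(G'),J]\cdot\adj[I,J]^{-1}\cdot\adj[I,V(G')]$$
has rank at most $r$ and agrees with $\adj$ on $A\times B$. Here $\adj'=0$ if $I$ and $J$ are empty.

Build a network with nodes $v^-,v^+$ for every $v\in V(G')$. It has arcs $v^-v^+$ of capacity $1$, and arcs $u^+v^-$ of capacity $s+1$ whenever $u=v$ or $\adj[u,v]\neq\adj'[u,v]$. Consider the cut whose first side consists of both nodes of each vertex of $A$ and the nodes $v^-$ with $v\in S\cap V(G')$. It satisfies the hypothesis of Claim~1, so we find a cut of capacity at most $s$ with both sides of size at least $n'/8$.

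Let $A'$ and $B'$ be the sets of vertices with both nodes on the first and on the second side, respectively. At most $s$ vertices are in neither set, so $|A'|,|B'|\geq n'/16-s/2\geq n'/32$. No arc of capacity $s+1$ is cut, so $\adj$ and $\adj'$ agree on $A'\times B'$. Hence $\rho_{G'}(A')\leq r+s$. \cqed

If $n\leq2^k$, apply Claim~2 recursively. This gives a rank decomposition of depth $\Oh(\log n)$. The cut-rank of $V_x$ is at most the sum of the ranks of the bipartitions made above $x$, so the width is $\Oh(k\log^2n)=\Oh(k^3)$. If $n>2^k$, then Theorem~\ref{thm:rw}(b) with $j=k+r$ runs in polynomial time and gives width $\Oh(k)$.

Initially all vertices are unassigned. As long as possible, choose a lowest node $x$ such that the unassigned vertices of $V_x$ induce a graph of rank-width greater than $r$. Make the unassigned vertices below each of its two children into a part. Every round assigns a vertex of $S$, so there are at most $k$ rounds. The vertices left at the end form one more part. Every part induces a graph of rank-width at most $r$. It is also a set $V_x$ minus at most $k$ other such sets, so its cut-rank is $\Oh(k^4)$.
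\end{proof}

We now fix some constants that depend only on $r$. Let $L=4^r$, and choose $t\geq2^{L^2}$ so large that, with
$$d=Lt\qquad\text{and}\qquad b=L(4d+1),\qquad\text{we have}\qquad b^L<2^t.$$
Let $P,Z\subseteq V(G)$ be disjoint and let $F$ be any graph with vertex set $P$. We call $F$ {\em $Z$-tame} if
\begin{enumerate}[(T1)]
\item every connected component of $F$ has at most $L$ traces on $Z$, and
\item $P$ has at most $b$ traces on every subset of $Z$ of size at most $d$.
\end{enumerate}
Traces are always taken in $G$. Any $L+1$ traces are separated by at most $L\leq d$ vertices, and therefore
\begin{equation}\label{eq:local}
F\text{ is $Z$-tame}\iff F\text{ is $Z'$-tame for every $Z'\subseteq Z$ with $|Z'|\leq d$.}
\end{equation}

\begin{lemma}\label{lem:dec}
There is a polynomial time algorithm that either correctly reports that $G$ has no modulator, or outputs a set $X$, a partition of $V(G)\setminus X$ into {\em pieces}, and a labeling $\lambda_P:P\to[L]$ of every piece $P$, such that
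\begin{enumerate}[(i)]
\item $|X|=\Oh(k^6)$, there are $\Oh(k^{6d+2})$ pieces, and each induces a graph of rank-width at most $r$;
\item if $X'\subseteq X$ and $|X\setminus X'|\leq k$, then two vertices of a piece $P$ with the same label and the same trace on $X'$ have the same neighbors outside $X\cup P$;
\item for every modulator $S$ and every piece $P$ there is a symmetric relation $R$ on the labels such that $G[P]\oplus R$ is $(X\setminus S)$-tame.
\end{enumerate}
\end{lemma}

\begin{proof}
We apply Lemma~\ref{lem:parts} and continue in three steps. We first construct $X$, then study the sets that have no tame flip, and finally cut each part into pieces.

\medskip\noindent{\bf Construction of $X$.}
For each part $U$, choose a basis among the columns of $\adj[U,V(G)\setminus U]$, remove it, and repeat until $k+1$ bases, possibly empty, have been chosen. Let $X$ consist of the vertices that index the chosen columns, over all parts. Then $|X|=\Oh(k^6)$.

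Let $X'\subseteq X$ with $|X\setminus X'|\leq k$. One of the $k+1$ bases chosen for $U$ lies in $X'$, and it spans the column of every vertex outside $U\cup X$. Consequently,
\begin{equation}\label{eq:outside}
\text{vertices of $U\setminus X$ with equal traces on $X'$ have the same neighbors outside $U\cup X$.}
\end{equation}

\noindent{\bf Wild sets.}
Fix a part $U$ and put $U_0=U\setminus X$. The {\em classes} of a set $P\subseteq U_0$ are obtained by grouping its vertices according to their traces on $U_0\setminus P$. A {\em flip of $P$} is a flip of $G[P]$ with the classes as colors. For $Z\subseteq X$, we call $P$ {\em $Z$-tame} if one of its flips is, and {\em $Z$-wild} otherwise.

Single vertices are tame. Moreover, every subset $P$ of a $Z$-tame set $P'$ is $Z$-tame. Indeed, every class of $P$ is contained in a class of $P'$, so a flip of $P'$ restricts to a flip of $P$.

\claim{3} Let $P\subseteq U_0$ have at most $L$ classes and let $X'\subseteq X$. If $P$ is $Z$-tame for every $Z\subseteq X'$ of size at most $d$, then $P$ is $X'$-tame.

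\cproof{3} Condition (T2) does not involve the flip, so it holds for $X'$. Suppose that each of the at most $2^{L^2}$ flips of $P$ violates (T1) on $X'$. Each of them then violates (T1) on some subset of $X'$ of size at most $L$. The union $Z$ of these subsets has size at most $L2^{L^2}\leq d$, and $P$ is $Z$-wild, a contradiction. \cqed

Put $h=2^{L^2(4d+1)}+1$.

\claim{4} Let $Z\subseteq X$ with $|Z|\leq d$, and let $P_1,\dots,P_h\subseteq U_0$ be pairwise disjoint sets with at most $L$ classes each. If $G^*=G[Z\cup P_1\cup\dots\cup P_h]$ has rank-width at most $r$, then some $P_i$ is $Z$-tame.

\cproof{4} Apply Lemma~\ref{lem:lca} to the set $Z$ of leaves in a rank decomposition of $G^*$ of width at most $r$. This partitions $V(G^*)\setminus Z$ into at most $4d+1$ sets $Q_1,Q_2,\dots$ of cut-rank at most $2r$ in $G^*$. Each $Q_j$ has at most $L$ traces on $V(G^*)\setminus Q_j$. In particular every $P_i$ has at most $b$ traces on $Z$, which gives (T2).

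Number the classes of each $P_i$, and the traces of each $Q_j$ on $V(G^*)\setminus Q_j$, by elements of $[L]$. The {\em kind} of a vertex $v\in P_i\cap Q_j$ is the triple formed by its class number $\lambda(v)$, the index $j$, and its trace number. There are at most $L^2(4d+1)$ kinds. By the choice of $h$, two of the sets, say $P_1$ and $P_2$, contain exactly the same kinds.

The adjacency of $u\in P_1$ and $v'\in P_2$ depends only on their classes. So there is a relation $R_0$ on $[L]$ such that $uv'\in E(G)$ exactly when $(\lambda(u),\lambda(v'))\in R_0$. Let $R=R_0\cap R_0^{-1}$.

Take $u,v\in P_1$ in different sets $Q_j$, and let $u',v'\in P_2$ have the same kinds as $u,v$. The vertices $v$ and $v'$ lie in one set $Q_j$ and have the same neighbors in $G^*$ outside it. Hence
$$uv\in E(G)\iff uv'\in E(G)\iff(\lambda(u),\lambda(v))\in R_0.$$
In the same way, $uv\in E(G)$ if and only if $vu'\in E(G)$, that is, if and only if $(\lambda(v),\lambda(u))\in R_0$. Thus $uv\in E(G)$ exactly when $(\lambda(u),\lambda(v))\in R$, and $uv$ is not an edge of $G[P_1]\oplus R$. Every component of this flip therefore lies in a single $Q_j$ and has at most $L$ traces on $Z$. This gives (T1). \cqed

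\noindent{\bf Construction of the pieces.}
If $U_0\neq\emptyset$, compute a rank decomposition $T$ of $G[U_0]$ of width at most $r$. For every region $D$ the set $V_D$ has at most $L$ classes, so we can test in polynomial time whether it is $Z$-wild. There are polynomially many regions.

Start with $M=\emptyset$. For each $Z\subseteq X$ with $|Z|\leq d$, perform the following step as long as possible, but at most $k+h$ times.
\begin{quote}
Find a component of $T\setminus\lcac(M)$ whose set of leaves is $Z$-wild. Inside it choose an inclusion-minimal region $D$ such that $V_D$ is $Z$-wild. Add to $M$ the neighbors of $D$ and one node of $D$.
\end{quote}
After such a step, every component of $T\setminus\lcac(M)$ that meets $D$ is a region properly contained in $D$. By minimality its set of leaves is $Z$-tame. Components only shrink later on, so the regions chosen for one set $Z$ are pairwise disjoint.

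Suppose that the step is performed $k+h$ times for $Z$. Every modulator $S$ avoids $h$ of the chosen sets $V_D$, and Claim~4 shows that $S$ must meet $Z$. If instead the step is performed fewer times, then the leaf sets of all final components are $Z$-tame.

The pieces in $U_0$ are the nonempty sets $V_D$ for the final components $D$, together with the singletons $\{v\}$ for the leaves $v\in M$. We label each piece by its classes. As $|M|\leq3(k+h)(|X|+1)^d$ for each part, (i) holds. Property (ii) follows from the definition of classes and from~\eqref{eq:outside}. Finally, let $S$ be a modulator. We have seen that every piece is $Z$-tame for all $Z\subseteq X\setminus S$ with $|Z|\leq d$, so Claim~3 gives (iii).
\end{proof}

\subsection{Results on Linear Equations}

The first lemma extends the rule of successive bases from~\cite{GLSS} so that sums modulo $m$ are preserved.

\begin{lemma}\label{lem:bases}
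Fix $m\geq2$. Given a finite set $\KK$, a map $\Phi:\KK\to\mathbb Z_m^\Delta$ and an integer $K\geq1$, one can compute in time polynomial in $|\KK|+\Delta+K$ a set $\BB\subseteq\KK$ with $|\BB|\leq K\Delta\log_2m$, and a multiset $\BB'$ of at most $m|\BB|$ elements of $\BB$, such that for every linear map $f:\mathbb Z_m^\Delta\to\mathbb Z_m$:
\begin{enumerate}[(a)]
\item $\sum_{C\in\KK\setminus\BB}f(\Phi(C))=\sum_{C\in\BB'}f(\Phi(C))$;
\item if $f(\Phi(C))\neq0$ for some $C$ in $\KK\setminus\BB$ or in $\BB'$, then $f(\Phi(C'))\neq0$ for at least $K$ elements $C'\in\BB$.
\end{enumerate}
\end{lemma}

\begin{proof}
We construct disjoint sets $\BB_1,\dots,\BB_K$. For $\BB_i$, scan the elements not used so far, and add an element whenever its vector lies outside the subgroup generated by the vectors already in $\BB_i$. Each addition at least doubles this subgroup, so $|\BB_i|\leq\Delta\log_2m$. Let $\BB$ be the union of these sets.

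The vector of any element of $(\KK\setminus\BB)\cup\BB_K$ lies in the subgroup generated by $\Phi(\BB_i)$, for every $i\in[K]$. In particular we can write
$$\sum_{C\in\KK\setminus\BB}\Phi(C)=\sum_{C\in\BB_K}a_C\Phi(C)\qquad\text{with }0\leq a_C<m.$$
Let $\BB'$ contain $a_C$ copies of each $C\in\BB_K$. Then (a) holds. In (b), the map $f$ cannot vanish on all of $\Phi(\BB_i)$ for any $i$, which gives $K$ elements. All steps amount to solving linear systems modulo $m$, and this takes polynomial time~\cite{KB}.
\end{proof}

A family of binary vectors {\em shatters} a set of coordinates if every binary pattern occurs on these coordinates. We include the short proof of the following known fact.

\begin{lemma}[see~\cite{Smo}]\label{lem:interp}
If $\mathcal A\subseteq\{0,1\}^N$ shatters no set of $t$ coordinates, then every function $\mathcal A\to\mathbb Z$ agrees on $\mathcal A$ with a multilinear integer polynomial of degree less than $t$.
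\end{lemma}

\begin{proof}
Start from any multilinear integer polynomial that represents the function. Let $I$ be a set of at least $t$ coordinates. Some pattern $(a_i)_{i\in I}$ does not occur in $\mathcal A$, so $\prod_{i\in I}(y_i-1+a_i)$ vanishes on $\mathcal A$. This expresses $\prod_{i\in I}y_i$ on $\mathcal A$ as an integer combination of monomials of lower degree. Repeat until the degree is less than $t$.
\end{proof}

We now apply this to the decomposition of Lemma~\ref{lem:dec}. Let $\Lambda_0=[L]\times2^{[L]}$, and fix $m\geq2$ such that $mH\equiv2mH$ for all $\Lambda_0$-colored graphs $H$. Fix also a linear order on $X$.

Let $P$ be a piece and $R$ a symmetric relation on $[L]$. The {\em cells} of $(P,R)$ are the connected components of $G[P]\oplus R$. Let $Z=\{z_1<\dots<z_j\}\subseteq X$ with $j\leq L$. For a cell $C$, we denote by $C^Z$ the graph $C$, with the edges of the flip, in which a vertex $v$ has the color
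$$\bigl(\lambda_P(v),\{i: z_i\in N_G(v)\}\bigr)\in\Lambda_0.$$
For a type $\tau$ over $\Lambda_0$, let $\mathrm{cost}(C,Z,\tau)$ be the least weight of a set whose deletion from $C^Z$ leaves a graph of type $\tau$, or $\infty$ if there is no such set. The flipped adjacency is definable from the original one and the colors, so Theorem~\ref{thm:cmr} computes these costs. We define two families of $0/1$ variables.
\begin{itemize}
\item For $A\subseteq Z\subseteq X$ with $|Z|\leq L$, let $y_{Z,A}(C)=1$ exactly when some vertex of $C$ has trace $A$ on $Z$.
\item For $Z\subseteq X$ with $|Z|\leq L$, types $\tau_0,\tau$, and $0\leq j\leq k$, let $x_{Z,\tau_0,\tau,j}(C)=1$ exactly when $C^Z$ has type $\tau_0$ and $\mathrm{cost}(C,Z,\tau)=j$.
\end{itemize}
Let $\Phi(C)\in\mathbb Z_m^\Delta$ list all products of one $x$-variable and fewer than $t$ of the $y$-variables. Then $\Delta=\Oh(k(|X|+1)^{Lt})=\Oh(k^{6d+1})$.

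Now let $X'\subseteq X$ be such that $G[P]\oplus R$ is $X'$-tame. Let $\TT(C)$ be the set of traces of $C$ on $X'$, so that $|\TT(C)|\leq L$. For a family $\TT$ of at most $L$ subsets of $X'$, let $Z_\TT$ be the lexicographically first among the smallest subsets of $X'$ that separate $\TT$. Its size is at most $L$. An {\em option} of $C$ is a tuple $(\TT,\tau_0,\tau,j)$ such that
$$\TT=\TT(C),\qquad C^{Z_\TT}\text{ has type }\tau_0,\qquad j=\mathrm{cost}(C,Z_\TT,\tau)\leq k.$$
Since weights are positive, every cell has exactly one option with $j=0$, namely $(\TT,\tau_0,\tau_0,0)$. We call it the {\em idle} option. Options depend on $X'$, but the vectors $\Phi(C)$ do not.

\begin{lemma}\label{lem:linear}
Suppose that $G[P]\oplus R$ is $X'$-tame, and let $o$ be an option of some cell of $(P,R)$. There is a linear map $f_o:\mathbb Z_m^\Delta\to\mathbb Z_m$ such that, for every cell $C$ of $(P,R)$, the value $f_o(\Phi(C))$ is $1$ if $o$ is an option of $C$ and $0$ otherwise.
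\end{lemma}

\begin{proof}
Let $y(C)$ be the vector of the values $y_{Z,A}(C)$ with $Z\subseteq X'$. We first show that $y(C)$ determines $\TT(C)$. Suppose that $A\in\TT(C)\setminus\TT(C')$. For each of the at most $L$ members of $\TT(C')$, choose a vertex on which it differs from $A$. These vertices form a set $Z$ with $y_{Z,A\cap Z}(C)=1$ and $y_{Z,A\cap Z}(C')=0$.

Next consider any $t$ coordinates of $y$. Their sets $Z$ have a union $Z^*\subseteq X'$ of size at most $Lt=d$. The values of these coordinates at $C$ depend only on the set of traces of $C$ on $Z^*$. By (T1) and (T2), this set consists of between $1$ and $L$ of the at most $b$ traces of $P$ on $Z^*$. So at most $b^L<2^t$ patterns occur, and the vectors $y(C)$ shatter no $t$ coordinates.

Write $o=(\TT,\tau_0,\tau,j)$. By Lemma~\ref{lem:interp}, the indicator of $\TT(C)=\TT$ is an integer polynomial in $y(C)$ of degree less than $t$. Its product with $x_{Z_\TT,\tau_0,\tau,j}(C)$ is the indicator that $o$ is an option of $C$. This product is an integer combination of the coordinates of $\Phi(C)$.
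\end{proof}

\subsection{Results on {\sf NP}-hardness}

\begin{lemma}\label{lem:hard}
If $\cc$ is infinite, then there is a polynomial time reduction from {\sc 3-SAT} to unweighted \cdel{}. It maps formulas of length $N$ to instances of size $\Oh(N^{c})$, where $c$ depends only on $r$.
\end{lemma}

\begin{proof}
We first show how to construct members of $\cc$ of roughly any size.

\claim{5} Given $n$, we can compute in time polynomial in $n$ a graph $H\in\cc$ with $n\leq|V(H)|\leq2n+\Oh(1)$.

\cproof{5} Let $\theta$ be the number of types over $[2^r]$. Start from a fixed $H\in\cc$ with more than $2^\theta$ vertices. Compute a rank decomposition of width at most $r$, and color each $H[V_x]$ by the traces on $V(H)\setminus V_x$. Some root-to-leaf path has more than $\theta$ nodes. So some node $x$ and a proper descendant $x'$ give colored graphs of the same type. Substitute a copy of $H[V_x]$ for $H[V_{x'}]$. The result is in $\cc$, so it again has rank-width at most $r$. It has more vertices than $H$, but at most twice as many. Repeat until there are at least $n$ vertices. \cqed

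Let $\sigma\geq2$ and $a=\lceil2\log_2\sigma\rceil+1$. Since $2\sigma^{2a}2^{-a^2}<1$, a random graph shows that there is a graph $\Omega$ on $[\sigma]$ in which any two disjoint sets of size $a$ have both an edge and a non-edge between them.

Put $\kappa=3\cdot2^ra$. Every induced subgraph of $\Omega$ with at least $\kappa$ vertices has rank-width greater than $r$. Otherwise it would have a bipartition of cut-rank at most $r$ with sides of size at least $2^ra$. Each side would contain $a$ vertices with equal traces on the other side, and these two sets would contradict the choice of $\Omega$. We fix a value $\sigma$ from Theorem~\ref{thm:lc} with $\kappa^2\sigma^{-\gamma}<1$. This choice depends only on $r$.

Given a formula, apply Theorem~\ref{thm:lc}, and then Claim~5 with $n=|E|$. Identify $E$ with a subset of $V(H)$. The vertices of $G$ are the vertices in $V(H)\setminus E$ and the triples $(e,\alpha,\beta)$ with $e\in E$ and $(\alpha,\beta)\in\Pi_e$. Let $\pi$ map $(e,\alpha,\beta)$ to $e$ and fix the other vertices. The adjacency of two distinct vertices $u,v$ is decided by the first rule that applies.
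\begin{enumerate}
\item If they are triples whose edges have the same left end and whose values $\alpha,\alpha'$ differ, they are adjacent exactly when $\alpha\alpha'\in E(\Omega)$.
\item If they are triples whose edges have the same right end and whose values $\beta,\beta'$ differ, they are adjacent exactly when $\beta\beta'\in E(\Omega)$.
\item Otherwise they are adjacent exactly when $\pi(u)\pi(v)\in E(H)$.
\end{enumerate}
Set $k=|V(G)|-|V(H)|$. The size of this instance is as claimed.

If an assignment satisfies all relations, keep $V(H)\setminus E$ and the $|E|$ triples that agree with the assignment. Only the third rule applies to these vertices, so they induce a copy of $H$.

Conversely, suppose that $G[Y]\in\cc$ and $|Y|\geq|V(H)|$. Then $Y$ contains at least $|E|$ triples. At each left vertex of the bipartite graph, these triples use fewer than $\kappa$ values $\alpha$. Otherwise the first rule would give an induced copy in $G[Y]$ of a $\kappa$-vertex induced subgraph of $\Omega$. Keep at each left vertex only the triples with a most frequent value. At least $|E|/\kappa$ triples remain, and the first rule applies to no pair of them.

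By the second rule, the remaining triples use fewer than $\kappa$ values $\beta$ at each right vertex. Again keep only a most frequent value. We are left with at least $|E|/\kappa^2>\sigma^{-\gamma}|E|$ triples that agree with a single assignment. They belong to distinct edges, all of which this assignment satisfies. Hence the formula is satisfiable.
\end{proof}

\subsection{The Main Theorem}

We now combine the decomposition with the results on linear equations.

\begin{theorem}\label{thm:main}
There is a function $g$ such that, for every CMSO-definable class $\cc$ of graphs of rank-width at most $r$, the problems \cdel{} and {\sc Weighted $\cc$-Deletion} have deterministic kernels of size $\Oh(k^{g(r)})$.
\end{theorem}

\begin{proof}
If $\cc$ is finite, we solve the problem in polynomial time by trying all vertex sets of bounded size as the remaining graph. So let $\cc$ be infinite. Apply Lemma~\ref{lem:dec}, and output a fixed no-instance if it reports that there is no modulator.

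\medskip\noindent{\bf The compressed instance.}
For every piece $P$ and every symmetric relation $R$ on $[L]$, apply Lemma~\ref{lem:bases} to the set $\KK_{P,R}$ of cells, the map $\Phi$, and $K=k+m$. Call the outputs $\BB_{P,R}$ and $\BB'_{P,R}$.

For every cell $C\in\BB_{P,R}$ we choose a set $W_C\subseteq V(C)$. For each $Z\subseteq X$ with $|Z|\leq L$, and each color that occurs in $C^Z$, we put one vertex of that color into $W_C$. Let $W$ be the union of $X$ and all the sets $W_C$. The compressed instance consists of $k$, the graph $G[W]$, the ordered set $X$ with its weights, and the following data for every pair $(P,R)$:
\begin{itemize}
\item the list of all $Z\subseteq X$ with $|Z|\leq d$ for which $G[P]\oplus R$ is not $Z$-tame;
\item for every $C\in\BB_{P,R}$, its multiplicity in $\BB'_{P,R}$, the values of its $x$-variables, and the set $W_C$ with its labels.
\end{itemize}
There are $\Oh(k^{6d+2})$ pairs $(P,R)$. Each keeps $\Oh(k^{6d+2})$ cells, and $|W_C|=\Oh(k^{6L})$. So the compressed instance is computable in polynomial time and has $\Oh(k^{c'})$ bits, where $c'$ depends only on $r$.

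\medskip\noindent{\bf Solutions as selections of options.}
A {\em configuration} consists of a set $X'\subseteq X$ with $w(X\setminus X')\leq k$ and, for every piece $P$, a relation $R_P$ such that $G[P]\oplus R_P$ is $X'$-tame. Given a configuration, its cells are the cells of the pairs $(P,R_P)$. The {\em global color} of a vertex $v\in P$ is $(P,\lambda_P(v),N_G(v)\cap X')$.

Define a symmetric relation $R^*$ on the global colors that occur. Two colors of the same piece $P$ are related if their labels are related by $R_P$. Two colors of different pieces are related if vertices of these colors are adjacent in $G$. By Lemma~\ref{lem:dec}(ii), this does not depend on the choice of the vertices.

For a graph $H$ with global colors, let $\Gamma(H)$ be obtained from the disjoint union of $H\oplus R^*$ and $G[X']$ by joining every vertex of $H$ to the subset of $X'$ named in its color. By Theorem~\ref{thm:comp}, whether $\Gamma(H)\in\cc$ depends only on the type of $H$. If $H_0$ is the disjoint union of all cells, with their flipped edges and global colors, then
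\begin{equation}\label{eq:gamma}
\Gamma(H_0\setminus S_0)=G\setminus\bigl((X\setminus X')\cup S_0\bigr)\qquad\text{for every }S_0\subseteq V(G)\setminus X.
\end{equation}

Let $o=(\TT,\tau_0,\tau,j)$ be an option of a cell $C$ in the piece $P$. Since $Z_\TT$ separates $\TT$, the colors in $C^{Z_\TT}$ translate into global colors, in a way that depends only on $P$ and $\TT$. Fix once and for all one graph of each type over $\Lambda_0$. The graph fixed for $\tau$ uses only colors that occur in $C^{Z_\TT}$. Let $H_{P,o}$ be this graph with its colors translated. It has constant size, and $mH_{P,o}\equiv2mH_{P,o}$.

A {\em selection} for a multiset of cells chooses one option for each member. Its {\em cost} is the sum of the last entries of the chosen options, and its {\em graph} $H$ is the disjoint union of the corresponding graphs $H_{P,o}$. The selection is {\em good} if its cost is at most $k-w(X\setminus X')$ and $\Gamma(H)\in\cc$.

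\claim{6} The input is a yes-instance if and only if, for some configuration, the set of all cells has a good selection.

\cproof{6} Let $S$ be a solution. By Lemma~\ref{lem:dec}(iii), the set $X'=X\setminus S$ extends to a configuration. For each cell $C$, with $\TT=\TT(C)$, choose the option whose type $\tau$ is that of $C^{Z_\TT}\setminus S$. It costs at most $w(S\cap V(C))$. The graph of this selection has the type of $H_0\setminus S$, so the selection is good by~\eqref{eq:gamma}.

Conversely, take a good selection. In every cell, delete a set of weight $j$ that realizes the chosen type $\tau$. By~\eqref{eq:gamma} and Theorem~\ref{thm:comp}, these sets together with $X\setminus X'$ form a solution. \cqed

The {\em reduced family} of a configuration consists, for every piece $P$, of the cells in $\BB_{P,R_P}$ and the additional copies listed in $\BB'_{P,R_P}$.

\claim{7} For every configuration, the set of all cells has a good selection if and only if the reduced family has one.

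\cproof{7} We exchange the cells of one piece $P$ at a time, and omit the subscripts $P,R_P$. Let $\DD$ and $\DD'$ be $\KK\setminus\BB$ and $\BB'$, in either order. Suppose that we have a good selection in which $P$ contributes $\BB$ and $\DD$. We construct one in which it contributes $\BB$ and $\DD'$.

Call a cell {\em active} if its chosen option is not idle. At most $k$ cells are active. Suppose that $C\in\DD$ is active, with option $o$. By Lemmas~\ref{lem:linear} and~\ref{lem:bases}(b), at least $k+m$ cells of $\BB$ have $o$ among their options. One of them, say $C'$, is not active. The first two entries of $o$ show that $C$ and $C'$ have the same idle option. So we can swap their choices without changing the cost or the graph of the selection. Repeating this, we may assume that no cell of $\DD$ is active.

Now replace $\DD$ by $\DD'$, and choose the idle option for all its members. The cost is unchanged. Consider an idle option $o$. By Lemmas~\ref{lem:linear} and~\ref{lem:bases}(a), the numbers of cells with this option in $\DD$ and in $\DD'$ are congruent modulo $m$. If these numbers are not both zero, then by Lemma~\ref{lem:bases}(b) at least $k+m$ cells of $\BB$ have option $o$, and at least $m$ of them are not active.

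Thus the numbers of times that $o$ is chosen in $P$ by the old and the new selection are either equal, or both at least $m$ and congruent modulo $m$. Since $mH_{P,o}\equiv2mH_{P,o}$, the graphs of the two selections have the same type. Hence the new selection is good. \cqed

\noindent{\bf Returning to \cdel.}
It remains to see that a configuration and a good selection for its reduced family can be verified from the compressed instance alone.

Guess $X'$ and the relations $R_P$. Check the weight of $X\setminus X'$, and check tameness with the stored lists and~\eqref{eq:local}. Let $C$ be a cell of the reduced family. The set $Z_{\TT(C)}$ was among the sets used to define $W_C$, so $W_C$ contains a vertex of every global color that occurs in $C$. We can therefore read $\TT(C)$ from $G[W]$, compute $Z_{\TT(C)}$, and read the options of $C$ from its $x$-variables. The graph $G[W]$ and the relations $R_P$ also give $R^*$ on all colors of the reduced family. Now guess a selection, check its cost, build $\Gamma(H)$ for its graph $H$, and test whether $\Gamma(H)\in\cc$.

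This is a nondeterministic algorithm whose running time is polynomial in the length of the compressed instance, with a degree that depends only on $r$. By Claims~6 and~7, it accepts exactly when the input is a yes-instance. The Cook--Levin theorem turns the compressed instance into a 3-CNF formula, and Lemma~\ref{lem:hard} turns the formula into an equivalent instance of unweighted \cdel{}. Each of the two steps increases the size by a polynomial whose degree depends only on $r$. This completes the proof.
\end{proof}

For classes of bounded treewidth we may use $\mathrm{CMSO}_2$, which also quantifies over edges and edge sets, and we may delete edges.

\begin{corollary}
Fix an integer $\eta$ and a $\mathrm{CMSO}_2$ sentence $\psi$, and let $\cc'$ be the class of graphs of treewidth at most $\eta$ that satisfy $\psi$.
\begin{enumerate}[(a)]
\item {\sc $\cc'$-Deletion} has a polynomial kernel.
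\item Consider the problem of reaching $\cc'$ by deleting vertices and edges of total weight at most $k$, for given positive integer weights. It reduces in polynomial time to instances of size $k^{\Oh(1)}$ of a problem in {\sf NP}. In particular, {\sc $\cc'$-Edge Deletion} has a polynomial kernel whenever it is {\sf NP}-hard.
\end{enumerate}
\end{corollary}

\begin{proof}
Treewidth at most $\eta$ is CMSO-definable, and on such graphs $\mathrm{CMSO}_2$ and CMSO have the same expressive power~\cite{CE}. So (a) follows from Theorem~\ref{thm:main}.

For (b), subdivide every edge $e$ by a vertex, also called $e$, of the same weight. Attach to it a triangle $ee'e''$, where $e'$ and $e''$ are new vertices of weight $k+1$. Call the result $G^*$. Sets $S$ of weight at most $k$ in $G^*$ correspond to sets of vertices and edges of the same weight in $G$.

The graph $G\setminus S$ can be recovered from $G^*\setminus S$ in first-order logic. Its vertices are the vertices that lie on no triangle and all of whose neighbors lie on triangles. Its edges are the vertices of degree four that lie on a triangle, and incidence is adjacency. So the statement $G\setminus S\in\cc'$ is a fixed CMSO sentence about $G^*\setminus S$. When it holds, $G^*\setminus S$ has treewidth at most $\max(\eta,2)$. Apply Theorem~\ref{thm:main} to the class of graphs of at most this treewidth that satisfy the sentence. To allow only edge deletions, give the vertices of $G$ weight $k+1$.
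\end{proof}

Finally, we show that heredity does matter when the width is unbounded. A {\em split graph} is a graph whose vertices can be partitioned into a clique and an independent set. Split graphs are characterized by three forbidden induced subgraphs, one of which is the 4-cycle, so deletion to split graphs has a polynomial kernel by the sunflower lemma.

\begin{proposition}\label{prop:split}
Deletion to connected split graphs has no polynomial kernel unless ${\sf NP}\subseteq{\sf coNP/poly}$.
\end{proposition}

\begin{proof}
Take a CNF formula with $n\geq1$ variables and add the clauses $x\vee\neg x$ for all variables $x$. Create a vertex for each literal, and make two literals adjacent unless they are complementary. For each clause add $n+2$ vertices adjacent exactly to its literals. Set $k=n$.

Two vertices of the clause $x\vee\neg x$ survive any $n$ deletions, and they form an induced 4-cycle with $x$ and $\neg x$. So a solution deletes exactly one literal of every variable and nothing else. Any such deletion leaves a split graph, which is connected exactly when the surviving literals satisfy the formula. A polynomial kernel would thus compress satisfiability to a size polynomial in the number of variables. This implies ${\sf NP}\subseteq{\sf coNP/poly}$~\cite{FS}.
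\end{proof}

\end{document}
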